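\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand{\calE}{\mathcal E}
\newcommand\les{\lesssim}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mmse}{mmse}
\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The multilinear restriction estimate for $C^1$ surfaces]{The multilinear restriction estimate for $C^1$ surfaces: optimal range and failure at the endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact range of the $k$-linear restriction estimate for transversal $C^1$ hypersurfaces. For $k\geq3$ it holds globally for every $p>\frac2{k-1}$, and it is false at $p=\frac2{k-1}$. The loss $R^\epsilon$ at the endpoint is optimal in this class. For Lipschitz hypersurfaces, however small the Lipschitz constant, a power of $R$ can be lost. The positive result holds for submanifolds of arbitrary dimensions under a Brascamp--Lieb condition.
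\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$. By a $C^1$ surface we mean a compact subset $S$ of an embedded $C^1$ submanifold of $\R^n$ of positive dimension. Its extension operator is
\[
\calE g(x)=\int_S e^{ix\cdot\zeta}g(\zeta)\,d\sigma(\zeta).
\]
Hypersurfaces $S_1,\dots,S_k$, $2\leq k\leq n$, are transversal if their unit normals satisfy
\begin{equation}\label{trans}
|N_1(\zeta_1)\wedge\dots\wedge N_k(\zeta_k)|\geq\nu>0\qquad\text{for all }\zeta_i\in S_i.
\end{equation}
The multilinear restriction problem asks for which $p$ transversality implies
\begin{equation}\label{MRE}
\Big\|\prod_{i=1}^k\calE_ig_i\Big\|_{L^p(\R^n)}\les\prod_{i=1}^k\|g_i\|_{L^2(S_i)}.
\end{equation}
Hyperplanes show that $p\geq\frac2{k-1}$ is necessary. We write $A(R)$ for the best constant in \eqref{MRE} when $p=\frac2{k-1}$ and $\R^n$ is replaced by a ball of radius $R$.

For smooth hypersurfaces, Bennett, Carbery and Tao \cite{BCT} proved that $A(R)\les_\epsilon R^\epsilon$, and the endpoint conjecture is that $A(R)\les1$. Guth \cite{Gu1} proved the Kakeya analogue of this conjecture, from which Bennett \cite{Ben} obtained $A(R)\les(\log R)^C$. The global estimate for $p>\frac2{k-1}$ was proved by Bourgain and Guth \cite{BG} under a curvature hypothesis, and by Tao \cite{Tao} for all sufficiently smooth hypersurfaces. Bejenaru \cite{Be2} gave a shorter proof for hypersurfaces of finite type and for analytic ones. The endpoint has recently been reached for the paraboloid by Lewko, as reported in \cite{HJ}; see also \cite{X} for curved surfaces.

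Condition \eqref{trans} involves only first derivatives, and no curvature is needed in the conclusion. So the natural class for the problem is $C^1$, and for $k=2$ the classical argument by Plancherel's theorem does give the endpoint in this class. The results above use more derivatives. In this paper we show that, for $k\geq3$,
\begin{center}
\emph{\eqref{MRE} holds for all transversal $C^1$ hypersurfaces if and only if $p>\frac2{k-1}$.}
\end{center}

Our first result contains the positive half. Let $\pi_{\zeta}$ be the orthogonal projection onto the tangent space at $\zeta$.

\begin{theo}\label{T1}
Let $S_1,\dots,S_k\subset\R^n$ be any finite number of $C^1$ surfaces, of any dimensions, and let $p_1,\dots,p_k>0$. Assume that for all $\zeta_i\in S_i$ and every subspace $V\subset\R^n$,
\begin{equation}\label{BL}
\dim V\leq\sum_{i=1}^kp_i\dim(\pi_{\zeta_i}V).
\end{equation}
Then for every $s>1$,
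\[
\int_{\R^n}\prod_{i=1}^k|\calE_ig_i|^{2sp_i}\,dx\les\prod_{i=1}^k\|g_i\|_{L^2(S_i)}^{2sp_i}.
\]
\end{theo}

For smooth submanifolds, local estimates of this type with a loss of $R^\epsilon$ are due to Bennett, Bez, Flock and Lee \cite{BBFL}. The proof of Theorem \ref{T1} also gives the following.

\begin{corol}\label{C1}
Let $S_1,\dots,S_k$ be $C^1$ hypersurfaces and let $p>\frac2{k-1}$.

i) If \eqref{trans} holds, then so does \eqref{MRE}. In particular $A(R)\les_\epsilon R^\epsilon$.

ii) Let $S_i'\subset S_i$ be $C^1$ surfaces of codimension $c_i$ in $S_i$. Assume that their normal spaces in $\R^n$ are linearly independent at every $(\zeta_i)\in\prod S_i'$. If $g_i$ is supported within distance $\mu_i\ll1$ of $S_i'$, then
\[
\Big\|\prod_{i=1}^k\calE_ig_i\Big\|_{L^p(\R^n)}\les\prod_{i=1}^k\mu_i^{c_i/2}\|g_i\|_{L^2(S_i)}.
\]
\end{corol}

Part ii) is a global $C^1$ version of the localized estimate of Bejenaru \cite{Be1,Be2}, which it implies by H\"older's inequality. Other localized estimates can be found in \cite{BDH}.

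The second result, which is the main one, shows that nothing more is true.

\begin{theo}\label{T2}
Let $3\leq k\leq n$ and $0<\epsilon_0\ll1$. In each statement below, $S_i$ is the graph of an $\epsilon_0$-Lipschitz function over a cube in the $i$-th coordinate hyperplane, so that $S_1,\dots,S_k$ are transversal. The lower bounds hold for all large $R$.

i) For every positive function $\kappa(R)$ tending to $0$, there are such hypersurfaces of class $C^1$ with $A(R)\geq R^{\kappa(R)}$.

ii) For every $0<a<\frac16$, there are such hypersurfaces of class $C^1$ with
\[
|N_i(\zeta)-N_i(\tilde\zeta)|\les\Big(\log\frac1{|\zeta-\tilde\zeta|}\Big)^{-a}\qquad\text{for }|\zeta-\tilde\zeta|\leq\tfrac12,
\]
and $A(R)\geq\exp((\log R)^c)$ for some $c>0$.

iii) There are such Lipschitz hypersurfaces with $A(R)\geq R^c$ for some $c>0$.
\end{theo}

Thus the endpoint conjecture and the logarithmic bound of \cite{Ben} both fail in $C^1$, and the theorem of \cite{BCT} fails for Lipschitz hypersurfaces. Our examples are not $C^{1,\alpha}$, and we do not decide the conjecture for smooth hypersurfaces.

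The closest earlier results concern the Kakeya problem for Lipschitz curves. Guth \cite{Gu2} proved an estimate with a small power loss when the Lipschitz constant is small. He and Jian \cite{HJ} showed that the endpoint fails for such curves, and they report an earlier announcement by Cs\"ornyei and Jones. Their example depends on bending the tubes. The Kakeya problem associated with our hypersurfaces involves straight tubes, and for these the endpoint is true \cite{Gu1}. Theorem \ref{T2} therefore shows that, in $C^1$, the loss in passing from Kakeya to restriction is real.

Section \ref{S2} contains notation, the results that we quote, and a reduction to graphs. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S3} and \ref{S4}.

For Theorem \ref{T1} we take a finite set of points where all the waves $\calE_ig_i$ are large. A metric Ramsey theorem and an entropy inequality produce large subsets which are Lipschitz graphs over the tangent spaces. On such a graph the point evaluations are almost orthogonal, by a single integration by parts. Matrices of point evaluations have also been used in this subject by Tacy \cite{Tac}. The entropy form of Brascamp--Lieb inequalities goes back to \cite{CC}.

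For Theorem \ref{T2} we construct periodic waves, with frequencies on graphs of slope $1/m$, which beat the sharp Loomis--Whitney constant by a factor $1+cm^{-6}$. We then multiply copies at separated scales, as in a Riesz product. The iteration of a small gain is also the basis of \cite{HJ}.

\section{Notation, known results and reductions}\label{S2}

We write $X\les Y$ for $X\leq CY$, where $C$ may depend on the dimensions, the exponents and the surfaces. The cardinality of a finite set $E$ is $|E|$, and the mean of a periodic function $F$ is $\la F\ra$.

We use two results from outside harmonic analysis. An ultrametric is a metric $u$ with $u(x,z)\leq\max(u(x,y),u(y,z))$. The following theorem is due to Mendel and Naor \cite{MN}; the earlier bound in \cite{BLMN} would also suffice.

\begin{theo}\label{ramsey}
Let $0<\eta<1$. Every finite metric space $(E,d)$ has a subset of cardinality at least $|E|^{1-\eta}$ which carries an ultrametric $u$ with $d\leq u\leq C\eta^{-1}d$. Here $C$ is absolute.
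\end{theo}

Let $X$ be a random vector in $\R^n$ with finitely many values and Shannon entropy $H(X)$. Let $Y_t=\sqrt t\,X+Z$, where $Z$ is an independent standard Gaussian vector, and write $\mmse(W\mid Y)=\E|W-\E[W\mid Y]|^2$. The identity of Guo, Shamai and Verd\'u \cite{GSV} gives
\begin{equation}\label{immse}
H(X)=\frac12\int_0^\infty\mmse(X\mid Y_t)\,dt.
\end{equation}

In this section and the next, $\pi_i$ denotes the orthogonal projection onto a fixed subspace $T_i\neq\{0\}$, and we assume that
\begin{equation}\label{BL0}
\dim V\leq\sum_ip_i\dim(\pi_iV)\qquad\text{for every subspace }V\subset\R^n.
\end{equation}
The next lemma is essentially known, see \cite{BCCT,GGOW}. We include a proof because we do not assume a scaling condition.

\begin{lema}\label{geom}
For $0<\eta<1$ there is an invertible matrix $M$ such that the orthogonal projections $\Pi_i$ with kernels $MT_i^\perp$ satisfy $\sum_ip_i|\Pi_iv|^2\geq(1-\eta)|v|^2$ for all $v$.
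\end{lema}

\begin{proof}
View $\pi_i$ as a map onto $T_i$. For symmetric matrices $B\geq I$ let
\[
F(B)=\sum_ip_i\log\det(\pi_iB\pi_i^*)-\log\det B.
\]
We claim that $F$ is bounded below. Write $B=\sum\lambda_je_je_j^*$, with $(e_j)$ orthonormal and $\lambda_1\geq\dots\geq\lambda_n\geq1$. Let $I_i$ be the set of $j$ such that $\pi_ie_j$ is not in the span of $\pi_ie_1,\dots,\pi_ie_{j-1}$. By \eqref{BL0}, $\sum_ip_i|I_i\cap[1,j]|\geq j$ for every $j$. Summation by parts gives
\[
\sum_ip_i\sum_{j\in I_i}\log\lambda_j\geq\sum_j\log\lambda_j.
\]
By the Cauchy--Binet formula, $\det(\pi_iB\pi_i^*)\geq|\bigwedge_{j\in I_i}\pi_ie_j|^2\prod_{j\in I_i}\lambda_j$. With the sets $I_i$ kept fixed, these wedge products stay away from zero for nearby frames. The claim follows from the compactness of $O(n)$.

Choose $B$ with $F(B)\leq\inf F+\eta^2/2$ and put $M=B^{-1/2}$. Then $\Pi_i=B^{1/2}\pi_i^*(\pi_iB\pi_i^*)^{-1}\pi_iB^{1/2}$. For $|v|=1$, comparison of $B$ with $B^{1/2}(I+\eta vv^*)B^{1/2}$ gives
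\[
\eta\sum_ip_i|\Pi_iv|^2\geq\sum_ip_i\log(1+\eta|\Pi_iv|^2)\geq\log(1+\eta)-\frac{\eta^2}2\geq\eta-\eta^2.\qedhere
\]
\end{proof}

We now pass to graphs. For a Lipschitz map $\Phi:T\to T^\perp$ and a function $f$ supported in the unit ball of $T$, set
\[
\calE_\Phi f(x)=\int_Te^{ix\cdot(\xi+\Phi(\xi))}f(\xi)\,d\xi.
\]

\begin{prop}\label{P}
Assume \eqref{BL0} and let $s>1$. There is $\epsilon>0$ with the following property. Let $\Phi_{i,t}:T_i\to T_i^\perp$ be $\epsilon$-Lipschitz maps and let $f_{i,t}$ be supported in the unit ball of $T_i$, both depending measurably on a parameter $t$. If $\int\|f_{i,t}\|_2^2\,dt\leq1$ and $\rho_i=\int|\calE_{\Phi_{i,t}}f_{i,t}|^2\,dt$, then
\[
\int_{\R^n}\prod_i\rho_i^{sp_i}\,dx\les1.
\]
\end{prop}

To deduce Theorem \ref{T1}, fix $(\zeta_i)\in\prod S_i$ and let $T_i$ be the tangent spaces there. Near $\zeta_i$, the surface $S_i$ lies in a translate of an $\epsilon$-Lipschitz graph over a small ball of $T_i$. We extend the graph to $T_i$ by composing with the nearest point projection onto that ball. The proposition, with no parameter, gives the estimate when each $g_i$ is supported near $\zeta_i$. By the Lebesgue number lemma we can cut each $S_i$ into finitely many pieces so that every product of pieces lies in one such neighborhood. Summing over the products proves the theorem.

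If subspaces $T_i^\perp$ are linearly independent, then $\sum_i\dim(V\cap T_i^\perp)\leq\dim V$. This is \eqref{BL0} with $p_i=\frac1{k-1}$, and part i) of Corollary \ref{C1} follows. For part ii), let $T_i$ be tangent to $S_i'$ at $\zeta_i$. Near $\zeta_i$, use as coordinates on $S_i$ the projection $\xi\in T_i$ and defining functions $t\in\R^{c_i}$ for $S_i'$. This gives a $C^1$ parametrization $\zeta_i+\xi+\Phi_{i,t}(\xi)$ with $\nabla_\xi\Phi_{i,0}(0)=0$. Since $|t|\les\mu_i$ on the support of $g_i$, Cauchy--Schwarz gives
\[
|\calE_ig_i|^2\les\mu_i^{c_i}\int|\calE_{\Phi_{i,t}}f_{i,t}|^2\,dt,\qquad\int\|f_{i,t}\|_2^2\,dt\les\|g_i\|_2^2,
\]
where $f_{i,t}$ is $g_i$ times the Jacobian. We conclude as before.

\section{The estimate above the endpoint}\label{S3}

In this section we prove Proposition \ref{P}. Let $\pi$ be the orthogonal projection onto a subspace $T$. We call a finite set $E\subset\R^n$ a \emph{$(\theta,D)$-graph over $T$} if it carries an ultrametric $u$ such that
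\[
|\pi(x-y)|\geq\theta|x-y|,\qquad|x-y|\leq u(x,y)\leq D|x-y|\qquad\text{for all }x,y\in E.
\]
The proof rests on two lemmas. Neither involves the diameter of $E$, and this is what makes the estimate global.

\begin{lema}\label{select}
For $0<\eta<1$ there are $\theta,D>0$ such that every finite nonempty $E\subset\R^n$ contains $(\theta,D)$-graphs $E_i$ over $T_i$ with $\prod_i|E_i|^{p_i}\geq|E|^{1-\eta}$.
\end{lema}

\begin{lema}\label{gram}
Given $\eta,\theta,D>0$, there are $\epsilon,L>0$ with the following property. If $\Phi:T\to T^\perp$ is $\epsilon$-Lipschitz, $f$ is supported in the unit ball, and $E$ is an $L$-separated $(\theta,D)$-graph over $T$, then
\[
\sum_{x\in E}|\calE_\Phi f(x)|^2\les|E|^\eta\|f\|_2^2.
\]
\end{lema}

\begin{proof}[Proof of Proposition \ref{P}]
Choose $\eta$ so that $s'=(1-\eta)^{-2}<s$. Take $\theta,D$ from Lemma \ref{select}, and then $\epsilon,L$ from Lemma \ref{gram}. Let $E$ be a finite $L$-separated subset of
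\[
\Omega_\lambda=\{x:\rho_i(x)>\lambda_i\text{ for all }i\}.
\]
Apply Lemma \ref{gram} to the subsets $E_i$ and integrate in $t$. This gives $\lambda_i|E_i|\les|E_i|^\eta$, and hence
\[
|E|^{(1-\eta)^2}\leq\prod_i|E_i|^{(1-\eta)p_i}\les\prod_i\lambda_i^{-p_i}.
\]
Taking $E$ maximal, we see that $\Omega_\lambda$ has measure $\les\prod_i\lambda_i^{-s'p_i}$. Since $\rho_i\les1$, the integral of $\prod\rho_i^{sp_i}$ is bounded by a constant times the sum of $\prod_i\lambda_i^{(s-s')p_i}$ over dyadic $\lambda_i\les1$. This sum converges.
\end{proof}

For Lemma \ref{select} we first prove a Brascamp--Lieb inequality with Lipschitz fibers. Call a set an \emph{$(i,\kappa)$-fiber} if $|\pi_i(x-y)|\leq\kappa|x-y|$ for any two of its points.

\begin{lema}\label{entropy}
For $0<\eta<1$ there is $\kappa>0$ such that the following holds. If, for each $i$, a finite nonempty set $E$ is partitioned into $n_i$ sets which are $(i,\kappa)$-fibers, then $|E|^{1-\eta}\leq\prod_in_i^{p_i}$.
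\end{lema}

\begin{proof}
Apply Lemma \ref{geom} with $\eta/2$. Let $X$ be uniformly distributed on $ME$, and let $\ell_i$ be the fiber of the $i$-th partition which contains $M^{-1}X$. Two values $x,y$ of $X$ with the same $\ell_i$ satisfy $|\Pi_i(x-y)|\leq C\kappa|x-y|$, where $C$ depends only on $M$. A variance is half the expected squared distance between two independent copies. Therefore
\[
\mmse(\Pi_iX\mid Y_t,\ell_i)\leq C^2\kappa^2\mmse(X\mid Y_t,\ell_i)\leq C^2\kappa^2\mmse(X\mid Y_t).
\]
We also have $\mmse((I-\Pi_i)X\mid Y_t,\ell_i)\leq\mmse((I-\Pi_i)X\mid Y_t)$. Adding the two bounds gives
\[
\mmse(X\mid Y_t)-\mmse(X\mid Y_t,\ell_i)\geq\mmse(\Pi_iX\mid Y_t)-C^2\kappa^2\mmse(X\mid Y_t).
\]
Apply \eqref{immse} to $X$ and to its conditional laws given $\ell_i$. Half the integral of the left side is then $H(X)-H(X\mid\ell_i)=H(\ell_i)\leq\log n_i$. Multiplying by $p_i$, summing, and using Lemma \ref{geom}, we obtain
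\[
\sum_ip_i\log n_i\geq\Big(1-\frac\eta2-C^2\kappa^2\sum_ip_i\Big)\log|E|.
\]
It remains to take $\kappa$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{select}]
Choose $\eta'>0$ with $(1-\eta')^{k+2}\geq1-\eta$. Let $D=C/\eta'$ be the distortion in Theorem \ref{ramsey}, let $\kappa$ be given by Lemma \ref{entropy} for $\eta'$, and put $\theta=\kappa/(2D^2)$. Apply Theorem \ref{ramsey} successively to the $k+1$ metrics
\[
d_0(x,y)=|x-y|,\qquad d_i(x,y)=|\pi_i(x-y)|+\theta|x-y|.
\]
We obtain $E'\subset E$ with $|E'|\geq|E|^{(1-\eta')^{k+1}}$, and ultrametrics $u_0,\dots,u_k$ on $E'$ with $d_i\leq u_i\leq Dd_i$.

Fix $i\geq1$ and let $\tau=\kappa/D$. Join distinct points $x,y\in E'$ when $u_i(x,y)<\tau u_0(x,y)$. If they are joined, then $|\pi_i(x-y)|\leq\kappa|x-y|$. If they are not, then $Dd_i(x,y)\geq\tau|x-y|$, which means that $|\pi_i(x-y)|\geq\theta|x-y|$. So cliques are $(i,\kappa)$-fibers, and independent sets are $(\theta,D)$-graphs over $T_i$.

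We claim that for every nonempty $F\subset E'$ there is a number $q(F)$ such that $F$ has both a partition into $q(F)$ cliques and an independent set of size $q(F)$. We use induction on $|F|$, the case $|F|=1$ being clear. A finite ultrametric space with at least two points splits into two nonempty parts such that all distances between the parts equal its diameter.

If $\diam_{u_i}F\geq\tau\diam_{u_0}F$, split $F=F_1\cup F_2$ in this way for $u_i$. No point of $F_1$ is joined to a point of $F_2$, and we take $q(F)=q(F_1)+q(F_2)$. Otherwise split $F$ for $u_0$. Now every point of $F_1$ is joined to every point of $F_2$. Merging cliques in pairs, we take $q(F)=\max(q(F_1),q(F_2))$. This proves the claim.

Let $E_i$ be the independent set found for $F=E'$. Then $E'$ is partitioned into $|E_i|$ fibers, and Lemma \ref{entropy} gives $\prod_i|E_i|^{p_i}\geq|E'|^{1-\eta'}\geq|E|^{1-\eta}$.
\end{proof}

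\begin{proof}[Proof of Lemma \ref{gram}]
For a bounded function $b$ on $T$, define
\[
G[b](x,y)=\int_Te^{i(x-y)\cdot(\xi+\Phi(\xi))}b(\xi)e^{-|\xi|}\,d\xi,\qquad G=G[1].
\]
Let $G[b]_{P,P'}$ be the matrix obtained by restricting to $P\times P'$, and let $G_P=G_{P,P}$. By duality it suffices to prove $\|G_E\|\leq G(0,0)|E|^\eta$ in operator norm. We do this by induction on $|E|$, the case $|E|=1$ being clear. By Cauchy--Schwarz in $\xi$,
\begin{equation}\label{CS}
\|G[b]_{P,P'}\|\leq\|b\|_\infty\|G_P\|^{1/2}\|G_{P'}\|^{1/2}.
\end{equation}

Let $|E|\geq2$. Take a smallest closed $u$-ball with more than $\frac23|E|$ points, and let $r_0$ be its $u$-diameter. It is a disjoint union of open $u$-balls of radius $r_0$, each with at most $\frac23|E|$ points. Some union $P$ of these has $\frac13|E|\leq|P|\leq\frac23|E|$. With $P'=E\setminus P$ we have $\diam_uP\leq r_0\leq\dist_u(P,P')$. In the Euclidean metric this gives
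\[
r:=\dist(P,P')\geq L,\qquad\diam P\leq Dr.
\]

Write $x-y=w=w'+w''$ with $w'\in T$ and $w''\in T^\perp$. The function $e^{iw\cdot(\xi+\Phi(\xi))-|\xi|}$ belongs to $W^{1,1}(T)$, so its gradient has integral zero. Hence, for $w'\neq0$,
\begin{equation}\label{IBP}
G(x,y)=-\sum_{\alpha,\beta}\frac{w'_\alpha w''_\beta}{|w'|^2}\,G[\partial_\alpha\Phi_\beta](x,y)-i\sum_\alpha\frac{w'_\alpha}{|w'|^2}\,G\Big[\frac{\xi_\alpha}{|\xi|}\Big](x,y).
\end{equation}
On $P\times P'$ we have $|w'|\geq\theta|w|$ and $|w|\geq r$. Multiply $w'_\alpha w''_\beta/|w'|^2$ and $rw'_\alpha/|w'|^2$ by smooth cutoffs in $|w'|/|w|$ and $|w|/r$. We see that each of them agrees on $P\times P'$ with a smooth function $\omega(w)$ such that $|\partial^\gamma\omega|\les_{\gamma,\theta}r^{-|\gamma|}$.

Cut off $x\mapsto\omega(x-y)$ smoothly to a cube of side comparable to $Dr$ around $P$, and expand it in a Fourier series. On $P\times P'$ we obtain
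\[
\omega(x-y)=\sum_le_l(x)c_l(y),\qquad|e_l|=1,\qquad\sum_l\sup_y|c_l(y)|\les_{\theta,D}1.
\]
So multiplying the entries of a $P\times P'$ matrix by $\omega(x-y)$ increases its norm by at most a constant. By \eqref{CS} and \eqref{IBP},
\[
\|G_{P,P'}\|\leq C(\theta,D)(\epsilon+L^{-1})\max(\|G_P\|,\|G_{P'}\|).
\]
The induction hypothesis now gives
\[
\|G_E\|\leq\big(1+C(\theta,D)(\epsilon+L^{-1})\big)\,G(0,0)\big(\tfrac23|E|\big)^\eta.
\]
This closes the induction if $\epsilon$ is small and $L$ is large.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

It suffices to treat $n=k$. For $n>k$ we replace $S_i$ by $S_i\times[-1,1]^{n-k}$ and use functions independent of the new variables. For $\zeta\in\R^k$, let $\zeta_i'\in\R^{k-1}$ be obtained by deleting the coordinate $\zeta_i$. We say that $\Lambda\subset\Z^k$ is \emph{$(i,m)$-flat} if
\[
|\zeta_i|\leq m^{-1}|\zeta_i'|\qquad\text{for all }\zeta\in\Lambda-\Lambda.
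\]

If $\rho_i\geq0$ is periodic, independent of $x_i$ and of mean one, then the Loomis--Whitney inequality says that $\la\prod\rho_i^{1/(k-1)}\ra\leq1$. The key point is that an arbitrarily small slope destroys this bound.

\begin{lema}\label{block}
There are $c_0>0$ and an integer $C_0$, depending only on $k$, such that the following holds for all large integers $m$. There are $(i,m)$-flat sets $\Lambda_i\subset B(0,m^{C_0})$, finitely many trigonometric polynomials $P_{i,\alpha}$ with spectrum in $\Lambda_i$, and a trigonometric polynomial $Q$ with spectrum in $\Z^k\cap B(0,m^{C_0})$, such that
\[
\sum_\alpha\la|P_{i,\alpha}|^2\ra=1,\qquad0\leq Q\leq\prod_{i=1}^k\Big(\sum_\alpha|P_{i,\alpha}|^2\Big)^{\frac1{k-1}},\qquad\la Q\ra\geq1+c_0m^{-6}.
\]
\end{lema}

\begin{proof}
Let $\gamma>0$ be a small constant depending on $k$, and put
\[
\lambda=2m^2,\qquad t=\lambda^{-1},\qquad\delta=\gamma t^2,\qquad K=\lambda^6,\qquad y=x_1-x_2,\qquad z=mx_3.
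\]
Define
\[
U=\cosh t-\cos(y+z),\qquad a=\delta\cos\lambda x_2,\qquad b=\delta\cos\lambda x_1,\qquad h=\frac1K\Big|\sum_{l=0}^{K-1}e^{2ilz}\Big|^2.
\]
Then $U\geq t^2/2$, so $|a|,|b|\leq2\gamma U$. The Fej\'er kernel $h$ has mean one and concentrates on the layers $z\in\pi\Z$:
\begin{equation}\label{fejer}
\la h\dist(z,\pi\Z)\ra\les K^{-1}\log K.
\end{equation}
The expansion of the Poisson kernel reads
\begin{equation}\label{poisson}
\frac1U=\frac1{\sinh t}\sum_{j\in\Z}e^{-t|j|}\cos(jy+jz).
\end{equation}
On the layers, $jz$ can be replaced by $\bar\jmath z$, where $\bar\jmath\in\{0,1\}$ is the parity of $j$. Accordingly we set
\[
\psi=\frac1{\sinh t}\sum_{|j|\leq K}e^{-t|j|}\cos(jy+\bar\jmath z).
\]
Thus $\psi$ has low frequency in $x_3$, and yet $\psi=U^{-1}+O(t^{-2}e^{-tK})$ on the layers. The sum of its coefficients is at most $(\cosh t-1)^{-1}\leq2t^{-2}$. Our densities are
\begin{equation}\label{rho}
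\rho_1=h(U+a),\quad\rho_2=h(U+b),\quad\rho_3=1+(a+b)\psi,\quad\rho_i=h(U+a+b)\ \text{ for }i\geq4.
\end{equation}

We first check that $\rho_i$ is a sum of terms $|P|^2$, where each $P$ has $(i,m)$-flat spectrum. We have
\[
U+a=\tfrac12|1-e^{i(y+z)}|^2+\tfrac\delta2|1+e^{i\lambda x_2}|^2+(\cosh t-1-\delta),
\]
and the last term is positive. Multiplying by $h$ writes $\rho_1$ as a sum of three squares. In the first square, the differences of frequencies have the form $(0,0,2lm)$ or $\pm(1,-1,(2l+1)m)$ with $l\in\Z$, where we list the first three coordinates only. In the other two squares, all frequencies have $\zeta_1=0$. So the three spectra are $(1,m)$-flat. The same argument applies to $\rho_2$. For $i\geq4$ the analogous squares do not depend on $x_i$.

Finally, $\rho_3=1+\sum c_\zeta\cos(\zeta\cdot x)$ with $\sum|c_\zeta|\leq4\gamma$. Every frequency in this sum has $|\zeta_1+\zeta_2|=\lambda$ and $|\zeta_3|\leq m$, so $\{0,\zeta\}$ is $(3,m)$-flat. Also $\rho_3$ is a nonnegative combination of $1$ and the squares $|1\pm e^{i\zeta\cdot x}|^2$. This completes the check. We note that
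\begin{equation}\label{means}
\la\rho_3\ra=1,\qquad\la\rho_i\ra=\cosh t\ \text{ for }i\neq3,\qquad\prod_i\la\rho_i\ra^{\frac1{k-1}}=\cosh t.
\end{equation}

Next we compute the gain. We have $\prod_i\rho_i^{1/(k-1)}=h\Theta$, where
\[
\Theta(x_1,x_2,z)^{k-1}=(U+a)(U+b)(U+a+b)^{k-3}\rho_3.
\]
Fix $z\in\pi\Z$. Then $\rho_3=(U+a+b)/U+O(e^{-tK})$. Since $(U+a)(U+b)=U(U+a+b)+ab$,
\[
\begin{split}
\Theta&=(U+a+b)\Big(1+\frac{ab}{U(U+a+b)}\Big)^{\frac1{k-1}}+O(e^{-tK})\\
&=U+a+b+\frac{ab}{(k-1)U}+O\Big(\frac{\gamma^2\delta^2}U\Big)+O(e^{-tK}).
\end{split}
\]
We average in $(x_1,x_2)$. Here $ab=\frac{\delta^2}2(\cos\lambda y+\cos\lambda(x_1+x_2))$, and $\lambda$ is even. By \eqref{poisson}, the mean of $1/U$ is $1/\sinh t$ and the mean of $ab/U$ is $\delta^2/(2e\sinh t)$. So on every layer the mean of $\Theta$ is
\[
\cosh t+\frac{\delta^2}{\sinh t}\Big(\frac1{2e(k-1)}+O(\gamma^2)\Big)+O(e^{-tK})\geq\cosh t+2ct^3
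\]
for some $c>0$, once $\gamma$ is fixed small and $m$ is large.

Everywhere we have $t^2\les\Theta\les1$, $\rho_3\geq\frac12$, $|\partial_zU|\leq1$ and $|\partial_z\rho_3|\leq4\gamma$. Hence $|\partial_z\Theta|\les t^{-2}$. By \eqref{fejer},
\begin{equation}\label{gain}
\la h\Theta\ra\geq\cosh t+2ct^3-O(t^{-2}K^{-1}\log K)\geq\cosh t+ct^3.
\end{equation}
Since $t^3=m^{-6}/8$, \eqref{means} and \eqref{gain} give the required gain.

It remains to put this in the stated form. The number of squares and their degrees are $m^{O(1)}$. Translating the spectrum of $P$ does not change $|P|$. For each $i$, translate the spectra by distinct multiples of a large fixed power of $m$, in a coordinate direction other than the $i$-th. Their union $\Lambda_i$ is then $(i,m)$-flat.

The Lipschitz constant of $\Theta$ in $x$ is $m^{O(1)}$. So a Fej\'er mean $\Theta'$ of $\Theta$, of degree $m^{O(1)}$, satisfies $|\Theta'-\Theta|\leq m^{-8}$. Since $\Theta\gtrsim m^{-4}$, we have $0\leq\Theta'-m^{-8}\leq\Theta$. We normalize each $\rho_i$ to have mean one and take $Q=h(\Theta'-m^{-8})/\cosh t$.
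\end{proof}

We now build the hypersurfaces. Let $m_1\leq m_2\leq\dots$ be integers, with $m_1$ large in terms of $k$ and $\epsilon_0$. A superscript $j$ indicates the objects of Lemma \ref{block} for $m=m_j$. Put
\[
r_0=1,\qquad r_j=m_j^{-C_0-3}r_{j-1}.
\]

Fix $i$ and write $\zeta'$ for $\zeta_i'$. Consider the function which equals $\zeta_i$ on $B(\zeta',\frac14)$ for each $\zeta\in\Lambda_i^j$, and vanishes outside $B(0,m_j^{C_0+2})$. By flatness it is well defined and $2/m_j$-Lipschitz on this domain. Extend it to $\R^{k-1}$ with the same Lipschitz constant and mollify at scale $\frac18$. We obtain a smooth function $\varphi_j$, supported in $B(0,m_j^{C_0+2}+1)$, such that
\[
\varphi_j=\zeta_i\ \text{ on }B(\zeta',\tfrac18)\ \text{ for }\zeta\in\Lambda_i^j,\qquad|\nabla\varphi_j|\leq\frac2{m_j},\qquad|\nabla^2\varphi_j|\les1.
\]
Let $Z_0=\{0\}$ and $Z_j=r_1\Lambda_i^1+\dots+r_j\Lambda_i^j$, and define
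\[
\Phi_j(\xi)=\sum_{\zeta\in Z_{j-1}}r_j\varphi_j\Big(\frac{\xi-\zeta'}{r_j}\Big),\qquad\Phi=\sum_{j\geq1}\Phi_j.
\]
Let $S_i$ be the graph $\zeta_i=\Phi(\zeta')$ over $[-1,1]^{k-1}$.

Each point of $Z_j$ has a unique representation as such a sum. The balls $B(\zeta',r_j/8)$, $\zeta\in Z_j$, are disjoint; we call them the balls of generation $j$. These balls, and the support of $\Phi_j$, lie inside the balls of generation $j-1$. On the ball around $\zeta'$ we have $\Phi_1+\dots+\Phi_j=\zeta_i$, with each summand constant. So at any point at most one $\nabla\Phi_j$ is nonzero, and $\Phi$ is $2/m_1$-Lipschitz. If $m_j\to\infty$, the series of gradients converges uniformly and $\Phi\in C^1$.

The later generations are arranged identically inside all balls of generation $J$. Hence
\begin{equation}\label{selfsim}
\Phi(\zeta'+\xi)=\zeta_i+\Psi_J(\xi)\qquad\text{for }\zeta\in Z_J,\ |\xi|\leq r_J/8,
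\end{equation}
where $\Psi_J$ does not depend on $\zeta$. Since $\Psi_J$ vanishes for $|\xi|=r_J/8$, we have $|\Psi_J|\leq r_J/m_1$.

We next test the estimate. Surface measure on $S_i$ is comparable to $d\xi$, so we may work with
\[
\calE_if(x)=\int e^{i(x_i'\cdot\xi+x_i\Phi(\xi))}f(\xi)\,d\xi.
\]
For $\alpha=(\alpha_1,\dots,\alpha_J)$ write $\prod_{j\leq J}P^j_{i,\alpha_j}(r_jx)=\sum_{\zeta\in Z_J}c_\zeta e^{ix\cdot\zeta}$. Set
\[
f_{i,\alpha}=\sum_{\zeta\in Z_J}c_\zeta1_{B(\zeta',\beta r_J)},
\]
where $\beta>0$ is small in terms of $k$. By the uniqueness of representations,
\begin{equation}\label{mass}
\sum_\alpha\|f_{i,\alpha}\|_2^2\approx r_J^{k-1}.
\end{equation}
By \eqref{selfsim},
\[
\calE_if_{i,\alpha}(x)=\prod_{j\leq J}P^j_{i,\alpha_j}(r_jx)\int_{|\xi|\leq\beta r_J}e^{i(x_i'\cdot\xi+x_i\Psi_J(\xi))}\,d\xi.
\]
On the cube $\Omega_J=[0,2\pi/r_J]^k$ the last phase is at most $1$ in absolute value, so the integral has size $\gtrsim r_J^{k-1}$. Therefore
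\begin{equation}\label{lower}
\begin{split}
\int_{\Omega_J}\prod_i\Big(\sum_\alpha|\calE_if_{i,\alpha}|^2\Big)^{\frac1{k-1}}dx&\gtrsim r_J^{2k}\int_{\Omega_J}\prod_{j\leq J}Q^j(r_jx)\,dx\\
&=(2\pi r_J)^k\prod_{j\leq J}\la Q^j\ra.
\end{split}
\end{equation}
For the equality, note that $\Omega_J$ is a period cell of the product. Also, if $\zeta^j$ is in the spectrum of $Q^j$ for each $j$, then $\sum r_j\zeta^j=0$ forces every $\zeta^j$ to vanish.

Apply the scalar estimate to $f_i=\sum_\alpha\omega_{i,\alpha}f_{i,\alpha}$, where the $\omega_{i,\alpha}$ are independent standard complex Gaussians. Raise it to the power $p=\frac2{k-1}$ and take expectations. The left side becomes a constant multiple of the left side of \eqref{lower}. On the right, \eqref{mass} and $p\leq2$ give $\E\prod_i\|f_i\|_2^p\les r_J^k$. With $R_J=2\pi\sqrt k/r_J$, we conclude that
\[
A(R_J)^{\frac2{k-1}}\gtrsim\prod_{j\leq J}(1+c_0m_j^{-6}),
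\]
where the constant depends only on $k$. Since $A$ is nondecreasing, for $R_J\leq R<R_{J+1}$ we have
\begin{equation}\label{final}
\log A(R)\geq cJm_{J+1}^{-6}-C,\qquad\log R\leq CJ\log m_{J+1}.
\end{equation}

The three parts of the theorem correspond to three choices of $(m_j)$. For iii), take $m_j=m_1$ for all $j$.

For i), let $m_j\to\infty$ so slowly that, for large $J$,
\[
m_{J+1}\leq J^{1/8}\qquad\text{and}\qquad m_{J+1}^{-7}\geq\sup_{R\geq2^J}\kappa(R).
\]
Since $R_J\geq2^J$, \eqref{final} gives $\log A(R)\geq m_{J+1}^{-7}\log R\geq\kappa(R)\log R$ for large $R$.

For ii), choose $a<b<\frac16$ and take $m_j=m_1+\lfloor(j-1)^b\rfloor$. Then \eqref{final} gives $\log A(R)\gtrsim J^{1-6b}$ and $\log R\les J\log J$, which proves the lower bound. To check the modulus of continuity, let $r_{j+1}\leq|\xi-\tilde\xi|\leq r_j$. The gradient of $\sum_{l<j}\Phi_l$ has Lipschitz constant $\les1/r_{j-1}$, and the gradient of $\sum_{l\geq j}\Phi_l$ is bounded by $2/m_j$. Since $\log(1/r_{j+1})\les j\log(j+1)$,
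\[
|\nabla\Phi(\xi)-\nabla\Phi(\tilde\xi)|\les\frac{r_j}{r_{j-1}}+\frac1{m_j}\les j^{-b}\les\Big(\log\frac1{|\xi-\tilde\xi|}\Big)^{-a}.
\]
This completes the proof of Theorem \ref{T2}.

\begin{thebibliography}{99}

\bibitem{BLMN} Y. Bartal, N. Linial, M. Mendel and A. Naor, \emph{On metric Ramsey-type phenomena}, Ann. of Math. \textbf{162} (2005).

\bibitem{Be1} I. Bejenaru, \emph{The multilinear restriction estimate: a short proof and a refinement}, arXiv:1601.03336.

\bibitem{Be2} I. Bejenaru, \emph{The multilinear restriction estimate: almost optimality and localization}, arXiv:1912.06664.

\bibitem{BDH} D. Beltran, J. Duncan and J. Hickman, \emph{Localised variants of multilinear restriction}, Publ. Mat. \textbf{70} (2026).

\bibitem{Ben} J. Bennett, \emph{Aspects of multilinear harmonic analysis related to transversality}, Contemp. Math. \textbf{612} (2014).

\bibitem{BBFL} J. Bennett, N. Bez, T. C. Flock and S. Lee, \emph{Stability of the Brascamp--Lieb constant and applications}, Amer. J. Math. \textbf{140} (2018).

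\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006).

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{CC} E. Carlen and D. Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. \textbf{19} (2009).

\bibitem{GGOW} A. Garg, L. Gurvits, R. Oliveira and A. Wigderson, \emph{Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling}, Geom. Funct. Anal. \textbf{28} (2018).

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory \textbf{51} (2005).

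\bibitem{Gu1} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010).

\bibitem{Gu2} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, arXiv:1409.4683.

\bibitem{HJ} Y. He and C. Jian, \emph{Endpoint curved Kakeya--Brascamp--Lieb inequalities and low regularity}, arXiv:2612.20799.

\bibitem{MN} M. Mendel and A. Naor, \emph{Ramsey partitions and proximity data structures}, J. Eur. Math. Soc. \textbf{9} (2007).

\bibitem{Tac} M. Tacy, \emph{The principle of simultaneous saturation: application to the $k$-linear restriction/extension problem}, arXiv:2501.18655.

\bibitem{Tao} T. Tao, \emph{Sharp bounds for multilinear curved Kakeya, restriction and oscillatory integral estimates away from the endpoint}, arXiv:1907.11342.

\bibitem{X} \emph{The endpoint $k$-linear restriction estimate for curved surfaces in $\R^n$}, preprint, arXiv:2612.45401.

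\end{thebibliography}

\end{document}
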